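\documentclass[12pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathscr O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Plurigenera in $\mu$-constant families]{Invariance of plurigenera for
$\mu$-constant families of hypersurface singularities}
\author{Claude}
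\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_t$ be a family of isolated hypersurface singularities in $\C^{n+1}$,
$n\geq2$, with constant Milnor number. We prove that all the plurigenera
$\delta_m$ of $V_t=\{f_t=0\}$ are independent of $t$, and that the log
canonical models of the pairs $(\C^{n+1},V_t)$ form a flat family. This
settles, in every dimension, the log canonical form of Teissier's problem on
simultaneous resolution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a local counterpart of the invariance of plurigenera.
Fix $n\geq2$, and let $\Delta$ be a disk centered at $0$. A
\emph{$\mu$-constant family} is a holomorphic function $F(z,t)=f_t(z)$,
defined near $\{0\}\times\Delta\subset\C^{n+1}\times\Delta$, such that
$f_t(0)=0$ and the origin is an isolated critical point of $f_t$ whose Milnor
number $\mu$ does not depend on $t$. The plurigenera of the germ
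$V_t=\{f_t=0\}$, introduced by Watanabe \cite{Wat80}, are
\[
 \delta_m(V_t):=\dim_{\C}
 \frac{H^0(V_t\setminus\{0\},mK_{V_t})}
 {\{\text{forms which are $L^{2/m}$ near }0\}},\qquad m\geq1.
\]
Teissier's problem on simultaneous resolution (see \cite{Tei80,LMS22}) asks
whether a $\mu$-constant family admits a simultaneous embedded resolution. We
study the part of this problem that does not depend on the choice of a
resolution.

\begin{prob}\label{prob}
Let $F$ be a $\mu$-constant family. Is $\delta_m(V_t)$ independent of $t$ for
every $m\geq1$? Do the log canonical models of the pairs $(\C^{n+1},V_t)$
form a flat family?
\end{prob}

The number $\delta_1$ is the geometric genus. It is determined by the
spectrum \cite{Sai83}, which is constant by the theorems of Varchenko
\cite{Var82} and Steenbrink \cite{Ste85}. For general $m$, Ishii proved that
$\delta_m$ is upper semicontinuous \cite{Ish86}, and she related the
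constancy of plurigenera to the existence of simultaneous models
\cite{Ish91}. Simultaneous embedded resolutions exist for Newton
non-degenerate families, by Leyton-\'Alvarez--Mourtada--Spivakovsky
\cite{LMS22}.

For $n=2$ the growth of $\delta_m$ is governed by Wahl's invariant
$-P\cdot P$ \cite{Wah90}. The work of Laufer \cite{Lau83} and Okuma
\cite{Oku01} ties its constancy to the problem of topological triviality, and
we claim no priority in that dimension. For $n\geq3$ the family is
topologically trivial by L\^e--Ramanujam \cite{LR76}, and equimultiple by
Fern\'andez de Bobadilla--Pe\l ka \cite{FP24}. Neither property is known to
control the plurigenera. To our knowledge, Problem \ref{prob} was open for
$n\geq3$ and every $m\geq2$.

For compact K\"ahler manifolds, Deng--Ning--Wang--Zhou \cite{DNWZ26} proved
the invariance of plurigenera when the canonical bundles are nef.
Li--P\u aun--Wang--Zhou \cite{LPWZ26} removed this assumption, and Liu--Wan
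\cite{LW26} and Hu--Liu \cite{HL26} treated pairs. All these results concern
log smooth families, so they apply to Problem \ref{prob} only after a
simultaneous resolution has been found. The difficulty is also of the
opposite kind. In our setting it is easy to extend forms from the special
fiber. What has to be proved is that a limit of integrable forms is
integrable.

For $0\leq c<1$, let $\mathcal I_m(f^c)$ be the ideal of germs $g$ such that
$|g|^{2/m}|f|^{-2c}$ is integrable near $0$. For $m=1$ this is the multiplier
ideal. Our main result answers both questions.

\begin{thm}[=Theorem \ref{thm:main}]
Let $F$ be a $\mu$-constant family. Then:
\begin{enumerate}
\item for every $m\geq1$ and $0<c<1$, the colength of $\mathcal I_m(f_t^c)$
is independent of $t$;
\item over a neighborhood of each point of $\Delta$, the log canonical models
of the pairs $(\C^{n+1},V_t)$ are the fibers of a flat family, obtained by
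blowing up an ideal on $\C^{n+1}\times\Delta$;
\item for every $m\geq1$, the plurigenus $\delta_m(V_t)$ is independent of
$t$.
\end{enumerate}
\end{thm}

We do not construct a simultaneous resolution, and Teissier's problem in its
full strength is not settled here. The main ingredients are:
\begin{itemize}
\item the mechanism of \cite{DNWZ26}: fiberwise K\"ahler--Einstein potentials
are quasi-psh on the total space \cite{Sch12,Pa17}, and the integrated
Monge--Amp\`ere equation determines their size;
\item the negatively curved Finsler metric of To--Yeung \cite{TY15}, which
bounds the variation of these potentials from above;
\item the Ohsawa--Takegoshi theorem, and the existence of log canonical
models due to Odaka--Xu \cite{OX12}.
\end{itemize}

The strategy is as follows. We replace $f_t$ by a polynomial $P_t$ and
compactify the level sets $\{P_t=s\}$ to hypersurfaces $X_{t,s}$ with ample
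canonical bundle. Because $\mu$ is constant, $X_{t,s}$ is smooth for
\emph{all} small $t$ as soon as $s$ is small and nonzero. Let $\phi_{t,s}$ be
its K\"ahler--Einstein potential. In \cite{DNWZ26}, positivity and the
normalization identity show that such potentials have minimal singularities.
Here the same two facts show that, for fixed $t$, they develop the
singularity of the log canonical model as $s\to0$. More precisely, their
Monge--Amp\`ere energy satisfies, on average,
\[
 (n+1)E(\phi_{t,s})\sim\vol(f_t)\log|s|^2,
\]
where $\vol(f_t)$ is the asymptotic colength of the ideals defining that
model. By the Schwarz lemma, the Laplacian of $E(\phi_{t,s})$ in $t$ is
bounded above independently of $s$. Hence $\vol(f_t)$ cannot jump up at
$t=0$. Rees's theorem on multiplicities turns this numerical statement into
the flatness of all the ideals.

Two further precedents should be mentioned. The asymptotics of the
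K\"ahler--Einstein energy in stable families were studied by
Song--Sturm--Wang \cite{SSW20}. The passage from constant volume to a
simultaneous model follows the pattern of Koll\'ar's numerical criteria
\cite[Chapter 5]{Kol23}.

\section{Preparations}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and we let
$(\OO,\fm)$ be the local ring of $\C^{n+1}$ at $0$. In this section
$f\in\fm$ has an isolated critical point with Milnor number $\mu$, and
$V=\{f=0\}$. Recall that $\fm^\mu$ is contained in the Jacobian ideal of $f$,
and that every germ with the same $(\mu+1)$-jet as $f$ is obtained from $f$
by a change of coordinates \cite[Section I.2]{GLS07}.

\subsection{Pluricanonical ideals}
For a prime divisor $E$ over the origin, put
\[
 N_E=\ord_Ef,\qquad M_E=\ord_E\fm,\qquad
 A_E=1+\ord_E(dz_1\wedge\dots\wedge dz_{n+1}).
\]
Fix a log resolution of the ideal $f\fm$ which is an isomorphism outside the
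origin. For $g\in\OO$, $0\leq c<1$ and $\tau\geq0$, a change of variables
gives
\begin{equation}\label{eq:int}
 |g|^{2/m}|f|^{-2c}|z|^{-2\tau}\in L^1_{\rm loc}
 \iff \ord_Eg>m(cN_E+\tau M_E-A_E)\ \text{ for all }E,
\end{equation}
where $E$ runs over the exceptional divisors of the resolution.

\begin{defn}
For $0<c\leq1$ and $\tau\geq0$, we set
\begin{align*}
 \fa_m(f;c,\tau)&:=\{g:\ord_Eg\geq m(cN_E+\tau M_E-A_E)\text{ for all }E\},\\
 \fa_m(f)&:=\fa_m(f;1,0),\\
 \fa_m^+(f)&:=\{g:\ord_Eg>m(N_E-A_E)\text{ for all }E\}.
\end{align*}
\end{defn}

By \eqref{eq:int}, we have $g\in\fa_m(f;c,\tau)$ if and only if
$|g|^{2/m}(|f|^{2c}|z|^{2\tau})^{-b}$ is integrable for every $0<b<1$. Thus
this ideal does not depend on the resolution, and its defining inequalities
hold for every divisor over the origin. Since orders are integers,
\begin{equation}\label{eq:perturb}
 \mathcal I_m(f^c)=\fa_m(f;c',0),\qquad \fa_m^+(f)=\fa_m(f;1,\tau)
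\end{equation}
whenever $c'-c>0$ and $\tau>0$ are small enough in terms of $m$, $c$ and the
numbers $N_E,M_E,A_E$ on the resolution. All these ideals are integrally
closed and have finite colength.

\begin{lem}\label{lem:jac}
We have $\fm^{\mu m}\subset\fa_m(f)$.
\end{lem}

\begin{proof}
The form $\frac{df}{f}\wedge\bigwedge_{j\neq i}dz_j=\pm\frac{\partial_if}{f}\,dz$
has at most a simple pole along $E$. Hence $\ord_E\partial_if\geq N_E-A_E$.
So $\fa_1(f)$ contains the Jacobian ideal, and therefore $\fm^\mu$. Finally,
$\fa_1(f)^m\subset\fa_m(f)$.
\end{proof}

\subsection{Log canonical models}
The next theorem is proved for algebraic pairs. It applies here because $f$
is a polynomial in suitable coordinates.

\begin{thm}[{\cite[Theorem 1.1]{OX12}}]
There is a unique projective modification $\pi:Y\to(\C^{n+1},0)$, with $Y$
normal, such that $(Y,\widetilde V+E_Y)$ is log canonical and
$K_Y+\widetilde V+E_Y$ is $\pi$-ample. Here $\widetilde V$ is the strict
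transform of $V$, and $E_Y$ is the reduced exceptional divisor. The map $\pi$
is an isomorphism outside the origin.
\end{thm}

This is the \emph{log canonical model} of $(\C^{n+1},V)$. Write
\[
 K_Y+\widetilde V+E_Y=\pi^*(K_{\C^{n+1}}+V)-D,\qquad
 D=\sum_{E\subset Y}(N_E-A_E)E.
\]
Then $-D$ is $\pi$-ample, and log canonicity says that
\begin{equation}\label{eq:lc}
 \ord_ED\geq N_E-A_E\quad\text{for every divisor $E$ over the origin.}
\end{equation}
It follows that $\fa_m(f)=\{g:\operatorname{div}(\pi^*g)\geq mD\}$. Hence
$Y=\Proj\bigoplus_m\fa_m(f)$, and every sufficiently divisible $q$ satisfies
\begin{equation}\label{eq:q}
 \fa_q(f)^k=\fa_{qk}(f)\quad(k\geq1),\qquad \fa_q(f)\OO_Y=\OO_Y(-qD).
\end{equation}
Let $e(\cdot)$ denote the Hilbert--Samuel multiplicity, with $e(\OO)=0$. We
define
\[
 \vol(f):=\frac{e(\fa_q(f))}{q^{n+1}}
 =\lim_m\frac{\dim\OO/\fa_m(f)}{m^{n+1}/(n+1)!},
\]
where the limit is taken over the multiples of $q$.

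\begin{thm}[\cite{Ree61}]\label{thm:rees}
If $J\subset I$ are ideals of finite colength in $\OO$ with $e(I)\geq e(J)$,
then $I$ is contained in the integral closure of $J$.
\end{thm}

\subsection{An Ohsawa--Takegoshi type lemma}

\begin{thm}[cf. {\cite[Chapter 13]{Dem12}}]\label{thm:OT}
Let $\Omega\subset\C^l$ be a ball, $\chi$ a psh function on $\Omega$, and $u$
a holomorphic function with $|u|\leq e^{-1}$. Assume that $du$ is generically
nonzero on each component of $H=\{u=0\}$. Then every holomorphic function $h$
on $H$ with $\int_H|h|^2e^{-\chi}|du|^{-2}<\infty$ has a holomorphic
extension $G$ to $\Omega$ with
$\int_\Omega|G|^2e^{-\chi}|u|^{-2}(\log|u|)^{-2}<\infty$.
\end{thm}

The following consequence is a variant of the $L^{2/m}$ extension theorem of
Berndtsson--P\u aun \cite{BP10}, and we use their iteration.

\begin{lem}\label{lem:ext}
Let $H=\{u=0\}$ be a reduced and irreducible hypersurface germ, $\varphi$ a
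psh germ, and $h$ a holomorphic germ on $H$ such that
$\int_H|h|^{2/m}e^{-\varphi}|du|^{-2}<\infty$. Then, for every $0<b<1$, there
is a holomorphic extension $G$ of $h$ such that
$|G|^{2/m}(e^{-\varphi}|u|^{-2})^b$ is locally integrable.
\end{lem}

\begin{proof}
We may assume that $h\neq0$ and $\varphi\leq0$, and we work on a small ball.
Put $w=e^{-\varphi}|u|^{-2}$ and fix $b<b'<1$. Let $G_0$ be any bounded
extension of $h$, and let $b_0=0$. Suppose that $G_j$ extends $h$ and that
$|G_j|^{2/m}w^{b_j}$ is integrable. Theorem \ref{thm:OT}, applied with
$\chi=\varphi+(1-\frac1m)\log|G_j|^2$, gives an extension $G_{j+1}$ for which
$|G_{j+1}|^2|G_j|^{-2+2/m}w^{b'}$ is integrable. Put
$b_{j+1}=\frac{b'}m+(1-\frac1m)b_j$. Then
\[
 |G_{j+1}|^{2/m}w^{b_{j+1}}
 =\bigl(|G_{j+1}|^2|G_j|^{-2+2/m}w^{b'}\bigr)^{1/m}
  \bigl(|G_j|^{2/m}w^{b_j}\bigr)^{1-1/m}
\]
is integrable by H\"older's inequality. Since $b_j\to b'$, we can take
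$G=G_j$ for large $j$.
\end{proof}

\begin{cor}\label{cor:delta}
We have
\[
 \delta_m(V)=\dim\frac{\OO}{\fa_m^+(f)+(f)}
 =\dim\frac{\OO}{\fa_m^+(f)}-\dim\frac{\OO}{\mathcal I_m(f^{1-1/m})}.
\]
\end{cor}

\begin{proof}
The germ $V$ is normal, and $K_V$ is generated by the residue form $dz/df$.
Thus $\delta_m(V)$ is the colength of the ideal of those $h\in\OO_V$ for
which $|h|^{2/m}|dz/df|^2$ is integrable. On the log resolution, $dz/df$ has
order $A_E-N_E-1$ along the intersection of $E$ with the strict transform of
$V$. So this ideal contains $\fa_m^+(f)\OO_V$.

Conversely, let $h$ belong to this ideal. On a resolution of $V$ we see that
integrability persists after multiplication by $|z|^{-2\tau}$, for some
$\tau>0$. Lemma \ref{lem:ext} and \eqref{eq:int} give an extension $G$ with
$\ord_EG>m(bN_E+b\tau M_E-A_E)$ for all $E$. If $b$ is close to $1$, then
$G\in\fa_m^+(f)$. This proves the first equality. The second one follows from
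$(\fa_m^+(f):f)=\mathcal I_m(f^{1-1/m})$, which holds by \eqref{eq:int}.
\end{proof}

\subsection{Families of K\"ahler--Einstein metrics}
Let $p:\mathcal X\to S$ be a smooth family of $n$-dimensional compact complex
manifolds with ample canonical bundles, over a connected complex manifold.
Assume that it is \emph{effectively parametrized}, that is, all its
Kodaira--Spencer maps are injective. The K\"ahler--Einstein metrics in the
classes $c_1(K_{X_y})$ induce a smooth metric on $K_{\mathcal X/S}$. Let
$\rho$ be its curvature form.

\begin{thm}[{\cite{Sch12}, \cite[Theorem 1 and its proof]{TY15}}]\label{thm:STY}
\leavevmode
\begin{enumerate}
\item We have $\rho\geq0$ on $\mathcal X$, and $p_*\rho^{n+1}$ is a positive
constant multiple of the Weil--Petersson form.
\item The base $S$ carries a Finsler metric
$h=\bigl(\sum_{\ell=1}^na_\ell\|\cdot\|_\ell^{2N}\bigr)^{1/2N}$ whose
holomorphic sectional curvature is bounded above by a negative constant. Here
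$N$ and the $a_\ell$ are positive constants, the $\|\cdot\|_\ell$ are the
generalized Weil--Petersson pseudonorms, and $\|\cdot\|_1$ is the
Weil--Petersson norm.
\end{enumerate}
\end{thm}

We only use from (2) that $h$ dominates a constant multiple of the
Weil--Petersson norm. By the Ahlfors--Schwarz lemma, there is then a constant
$C$ such that
\begin{equation}\label{eq:schwarz}
 \gamma^*(p_*\rho^{n+1})\leq C\,\omega_\Delta
 \qquad\text{for every holomorphic map }\gamma:\Delta\to S,
\end{equation}
where $\omega_\Delta$ is the Poincar\'e form.

Let $\theta$ be a K\"ahler form on a compact manifold $X$ of dimension $n$.
The Monge--Amp\`ere energy of a smooth $\theta$-psh function $u$ is
\[
 E(u):=\frac1{n+1}\sum_{j=0}^n\int_Xu\,(\theta+dd^cu)^j\wedge\theta^{n-j}.
\]
It is concave: for any two such functions (see \cite{BBGZ13}),
\begin{equation}\label{eq:concave}
 E(u)-E(v)\leq\int_X(u-v)(\theta+dd^cv)^n.
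\end{equation}
If $u$ and $\theta$ are defined on the total space of a smooth family $p$,
with $\theta$ closed, then on the base we have
\begin{equation}\label{eq:ddcE}
 (n+1)\,dd^cE(u)=p_*\bigl((\theta+dd^cu)^{n+1}-\theta^{n+1}\bigr).
\end{equation}

\section{Extension of pluricanonical ideals from the fibers}\label{sec:ext}

From now on $F$ is a $\mu$-constant family, and we shrink $\Delta$ around $0$
when needed. Choose a ball $\mathbb B$ on whose closure the origin is the
only critical point of $f_0$. For small $t$, the critical points of $f_t$ in
$\mathbb B$ have total multiplicity $\mu$, so the origin is the only one. Put
$\mathcal U=\mathbb B\times\Delta$ and $\Sigma=\{0\}\times\Delta$.

Take a log resolution $\mathcal W\to\mathcal U$ of the ideal
$F\cdot(z_1,\dots,z_{n+1})$ which is an isomorphism outside $\Sigma$. Let
$\mathcal E_j$ be the exceptional divisors which dominate $\Delta$, and
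define $N_j,M_j,A_j$ as before, using $F$, the ideal of $\Sigma$ and
$dz\wedge dt$. After shrinking $\Delta$, we may assume that the other
exceptional divisors lie over $t=0$, and that all the strata are smooth over
$\Delta\setminus\{0\}$. Then, for $t\neq0$, the fiber $\mathcal W_t$ is a log
resolution of $f_t\fm$. Its exceptional divisors are the components of the
$\mathcal E_j\cap\mathcal W_t$, with numerical data $N_j,M_j,A_j$.

Let $\fA_m(c,\tau)\subset\OO_{\mathcal U}$ be the coherent ideal sheaf defined
by the conditions
\[
 \ord_{\mathcal E_j}G\geq m(cN_j+\tau M_j-A_j)\quad\text{for all }j,
\]
and put $\fA_m=\fA_m(1,0)$. Note that $\fA_m\fA_{m'}\subset\fA_{m+m'}$. The
quotient $\OO_{\mathcal U}/\fA_m(c,\tau)$ is supported on $\Sigma$. It has no
torsion over $\Delta$, because $\ord_{\mathcal E_j}(t-t_0)=0$ for every $t_0$.
So it is locally free of finite rank over $\Delta$. Thus the restricted
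ideals $\fA_m(c,\tau)|_t\subset\OO$ have constant colength, and
\begin{equation}\label{eq:flat}
 \fA_m(c,\tau)\cap(t-t_0)=(t-t_0)\,\fA_m(c,\tau).
\end{equation}

\begin{prop}\label{prop:ext}
For every $t_0\in\Delta$ we have
$\fa_m(f_{t_0};c,\tau)\subset\fA_m(c,\tau)|_{t_0}$, with equality if
$t_0\neq0$. In particular, $\vol(f_t)$ is constant on $\Delta\setminus\{0\}$.
\end{prop}

\begin{proof}
Let $g\in\fa_m(f_{t_0};c,\tau)$ and $0<b<1$. Apply Lemma \ref{lem:ext} at the
point $(0,t_0)$, with $u=t-t_0$ and $\varphi=b\log(|F|^{2c}|z|^{2\tau})$. We
obtain an extension $G$ of $g$ such that
$|G|^{2/m}(|F|^{2c}|z|^{2\tau})^{-b^2}$ is integrable. Hence
\[
 \ord_{\mathcal E_j}G>m\bigl(b^2(cN_j+\tau M_j)-A_j\bigr)
\]
along every component of $\mathcal E_j$ over a neighborhood of that point.
Orders are integers, so $G\in\fA_m(c,\tau)$ if $b$ is close enough to $1$.
For $t_0\neq0$, the reverse inclusion follows by restriction to
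$\mathcal W_{t_0}$.
\end{proof}

\section{K\"ahler--Einstein potentials and the volume of a singularity}

The aim of this section is the following theorem.

\begin{thm}\label{thm:vol}
For a $\mu$-constant family, we have $\vol(f_0)\leq\vol(f_t)$ for all small
$t\neq0$.
\end{thm}

\subsection{A projective model}
Put $k=\mu+1$, $d=\mu+n+5$ and $a=d-n-2=\mu+3$. Let $Q$ be a homogeneous
polynomial of degree $d$, and set
\[
 P_t:=j^kf_t+z_1^{k+1}+Q,
\]
where $j^kf_t$ is the Taylor polynomial of order $k$ at the origin. By finite
determinacy, the germ of $P_t$ at $0$ has Milnor number $\mu$, and
$\vol(P_t)=\vol(f_t)$. By Bertini's theorem we can choose $Q$ so that
$\{Q=0\}\subset\mathbb P^n$ is smooth, and so that $0$ is the only critical
point of $P_0$ on $\{P_0=0\}$. Let $S$ be the set of polynomials of the form
\[
 P=(\text{polynomial of degree}\leq k)+z_1^{k+1}+Q
\]
whose zero set has smooth closure in $\mathbb P^{n+1}$. It is a Zariski open
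subset of an affine space. Smoothness at infinity is automatic.

\begin{lem}\label{lem:model}
\leavevmode
\begin{enumerate}
\item After shrinking $\Delta$, there is $\varepsilon>0$ such that, for every
$t\in\Delta$, the origin is the only critical point of $P_t$ where
$|P_t|<\varepsilon$. In particular, $P_t-s\in S$ for $t\in\Delta$ and
$0<|s|<\varepsilon$.
\item The family of hypersurfaces over $S$ is effectively parametrized.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $\nabla Q$ vanishes only at $0$, the critical points of $P_t$ stay
in a bounded set. So, for small $t$, they are close to those of $P_0$. Those
close to the origin have total multiplicity $\mu$, and hence reduce to the
origin. The others have critical values close to the nonzero critical values
of $P_0$.

(2) Let $P'$ be a tangent vector at $P\in S$, so that $\deg P'\leq k$, and
assume that its Kodaira--Spencer class vanishes. By the normal bundle and
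Euler sequences, the homogenization of $P'$ in degree $d$ lies in the
Jacobian ideal of the homogenization of $P$. In affine coordinates this means
that
\[
 P'=\sum_{i=1}^{n+1}\ell_i\,\partial_iP+\ell_0P^\sharp,\qquad
 P^\sharp=\sum_j(d-j)P_{(j)},
\]
where $\deg\ell_i\leq1$ and $P_{(j)}$ is the homogeneous part of $P$ of
degree $j$. The polynomial $P^\sharp$ has degree exactly $k+1$. Hence
$\sum_i\ell_i\partial_iQ$ has degree at most $k+2<d-1$, and so it vanishes.
The $\partial_iQ$ form a regular sequence of forms of degree $d-1\geq2$, so
$\ell_i=0$ for $i\geq1$. Then $P'=\ell_0P^\sharp$ has degree at most $k$,
which forces $P'=0$.
\end{proof}

Let $X_{t,s}\subset\mathbb P^{n+1}$ be the closure of $\{P_t=s\}$, for
$t\in\Delta$ and $|s|<\varepsilon$. These hypersurfaces form a proper family
$p$ which is a submersion except along $\{z=0,\,s=0\}$. The residue form
$dz/dP_t$ generates the relative canonical bundle on the affine part, and it
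vanishes to order $a$ at infinity. Therefore
\[
 \nu:=(1+|z|^2)^a\,\Bigl|\frac{dz}{dP_t}\Bigr|^2
\]
is a smooth positive relative volume form wherever $p$ is a submersion. It
induces a metric on the relative canonical bundle with curvature
$\theta:=a\,dd^c\log(1+|z|^2)$. For $s\neq0$, the Aubin--Yau theorem gives a
unique smooth $\theta$-psh solution $\phi_{t,s}$ of
\begin{equation}\label{eq:KE}
 (\theta+dd^c\phi_{t,s})^n=e^{\phi_{t,s}}\nu\quad\text{on }X_{t,s}.
\end{equation}
These solutions define a smooth function $\phi$ over $\{s\neq0\}$. The form
$\theta+dd^c\phi$ is the pull-back of the form $\rho$ of the family over $S$.
By Theorem \ref{thm:STY},
\begin{equation}\label{eq:pos}
 \theta+dd^c\phi\geq0\quad\text{on the total space over }\{s\neq0\}.
\end{equation}
Integration of \eqref{eq:KE} gives the normalization identity
\begin{equation}\label{eq:norm}
 \int_{X_{t,s}}e^{\phi}\nu=\Lambda:=da^n.
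\end{equation}
By \eqref{eq:concave}, \eqref{eq:norm} and Jensen's inequality, every smooth
$\theta$-psh function $u$ on $X_{t,s}$ satisfies
\begin{equation}\label{eq:jensen}
 E(\phi_{t,s})\geq E(u)-\Lambda\log\Bigl(\Lambda^{-1}\int_{X_{t,s}}e^u\nu\Bigr).
\end{equation}

Let $d\lambda$ denote Lebesgue measure. For small $r>0$, we write
$\mathcal M_r$ for the average of a function of $s$ over the annulus
$\{r<|s|<2r\}$ with respect to $d\lambda(s)$. For fixed $t$, the measure
$\nu\,d\lambda(s)$ is a constant multiple of $(1+|z|^2)^ad\lambda(z)$. It is
thus a smooth volume form on the manifold
\[
 Z_t:=p^{-1}\bigl(\{t\}\times\{|s|<\varepsilon\}\bigr),
\]
also at the origin, and it depends smoothly on $t$.

\subsection{Asymptotics of the energy}

\begin{prop}\label{prop:energy}
For every $t\in\Delta$,
\[
 \lim_{r\to0}\frac{(n+1)\,\mathcal M_rE(\phi_{t,s})}{\log r^2}=\vol(f_t).
\]
\end{prop}

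\begin{proof}
Fix $t$ and write $f=P_t$, $Z=Z_t$, $X_s=X_{t,s}$. Near its only critical
point, the map $s:Z\to\C$ is the function $f$ on a neighborhood of
$0\in\C^{n+1}$. Choose $q$ as in \eqref{eq:q}. By Lemma \ref{lem:jac}, the
ideal $\fa_q(f)$ is generated by polynomials $g_i$ of degree at most $\mu q$,
among which we include all the monomials of degree $\mu q$. Set
\[
 \psi:=\frac1q\log\sum_i|g_i|^2-\mu\log(1+|z|^2).
\]
This function is smooth on $\mathbb P^{n+1}\setminus\{0\}$. It is
$\theta$-psh, since $a\geq\mu$. We denote by $\psi_s$ and $\phi_s$ the
restrictions to $X_s$.

\smallskip
\emph{Step 1. The energy of $\psi$.} Since $\psi$ has at most an isolated
pole on $Z$, the current
\[
 T=\sum_{j=0}^n\psi\,(\theta+dd^c\psi)^j\wedge\theta^{n-j}
\]
has locally finite mass, and $dd^cT=(\theta+dd^c\psi)^{n+1}-\theta^{n+1}$.
The mass of this measure on $X_0$ is its mass at the origin, which is
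$e(\fa_q(f))/q^{n+1}=\vol(f)$; see \cite[Lemma 2.1]{Dem09}. The direct image
of $T$ on the disk is therefore a difference of subharmonic functions. It
equals $(n+1)E(\psi_s)$ for $s\neq0$, and its $dd^c$ has mass $\vol(f)$ at
$s=0$. Consequently,
\begin{equation}\label{eq:Epsi}
 (n+1)\,\mathcal M_rE(\psi_s)=\vol(f)\log r^2+o(|\log r|).
\end{equation}

\emph{Step 2. The lower bound.} Put $I(s)=\int_{X_s}e^\psi\nu$, and let
$0<b<1$. Since $g_i\in\fa_q(f)$, the function $e^\psi|s|^{-2b}$ is integrable
near the origin of $Z$. It is also locally integrable elsewhere, because $s$
is a submersion there. So $I(s)|s|^{-2b}$ is integrable near $s=0$, and
\[
 \mathcal M_r\log I\leq\log\mathcal M_rI\leq(2-2b)|\log r|+C_b.
\]
As $b<1$ is arbitrary, \eqref{eq:jensen} gives
\begin{equation}\label{eq:lower}
 \mathcal M_rE(\phi_s)\geq\mathcal M_rE(\psi_s)-o(|\log r|).
\end{equation}

\emph{Step 3. The upper bound.} We claim that $\phi\leq\psi+C$ for
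$0<|s|\leq\varepsilon/2$. Let $\widehat Z\to Z$ be the modification given at
the origin by the log canonical model of $f$. Let $\Gamma$ be a component of
the divisor $\{s=0\}$ in $\widehat Z$. Put $(N,A)=(N_\Gamma,A_\Gamma)$ if
$\Gamma$ is exceptional, and $(N,A)=(1,1)$ otherwise.

Consider a point of $\Gamma$ at which both $\widehat Z$ and the reduced
divisor $\{s=0\}$ are smooth. The remaining points of $\{s=0\}$ form an
analytic set of codimension at least two in $\widehat Z$. Choose coordinates
$(w_0,w')$ such that $s=w_0^N$. By \eqref{eq:q},
\[
 \psi=(N-A)\log|w_0|^2+O(1).
\]
Each slice $\{w_0=\mathrm{const}\neq0\}$ is an open subset of some $X_s$. On
it, $\nu$ is uniformly comparable to $|w_0|^{2(A-N)}d\lambda(w')$. Hence
\eqref{eq:norm} gives
\[
 \int e^{\phi(w_0,w')}\,d\lambda(w')\leq C|w_0|^{2(N-A)}.
\]
The sub-mean inequality in the variables $w'$ now shows that $\phi-\psi$ is
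bounded above near our point.

Near any point of $\widehat Z$, let $h$ generate the pull-back of $\fa_q(f)$,
and let $\chi$ be the pull-back of a smooth local potential of $\theta$. By
\eqref{eq:pos}, the function $\phi+\chi-\frac1q\log|h|^2$ is psh outside
$\{s=0\}$, and it differs from $\phi-\psi$ by a bounded function. We have
just seen that it is locally bounded above outside a set of codimension two.
Since $\widehat Z$ is normal, the extension theorems of Grauert--Remmert
\cite{GR56} show that it extends to a psh function across $\{s=0\}$. In
particular it is locally bounded above everywhere, and the claim follows by
properness.

By the claim and \eqref{eq:concave}, we have $E(\phi_s)\leq E(\psi_s)+C\Lambda$.
Together with \eqref{eq:Epsi} and \eqref{eq:lower}, this proves the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vol}]
Fix a closed disk $\{|t|\leq R\}\subset\Delta$, and consider the smooth
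functions
\[
 u_r(t):=\frac{(n+1)\,\mathcal M_rE(\phi_{t,s})}{\log r^2}.
\]
All the constants below are independent of $r$, $s$, and $|t|\leq R$.

The volume of $Z_t\cap\{|s|\leq\varepsilon/2\}$ with respect to
$\nu\,d\lambda(s)$ is uniformly bounded. Hence
$\mathcal M_r\bigl(\int_{X_{t,s}}\nu\bigr)\leq Cr^{-2}$. From
\eqref{eq:jensen} with $u=0$ and the concavity of the logarithm we obtain
\begin{equation}\label{eq:bounded}
 u_r(t)\leq C.
\end{equation}

Next fix $0<|s|<\varepsilon$. By Lemma \ref{lem:model}, the formula
$\gamma_s(t)=P_t-s$ defines a holomorphic map from the \emph{whole} disk
$\Delta$ to $S$. Since $\theta\geq0$, formulas \eqref{eq:ddcE} and
\eqref{eq:schwarz} give
\[
 (n+1)\,dd^c_tE(\phi_{t,s})\leq\gamma_s^*(p_*\rho^{n+1})\leq C\,dd^c|t|^2.
\]
We average in $s$ and divide by the negative number $\log r^2$. This shows
that $u_r(t)+C|t|^2/|\log r^2|$ is subharmonic, so
\[
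 u_r(0)\leq\frac1{2\pi}\int_0^{2\pi}u_r(Re^{\sqrt{-1}x})\,dx
 +\frac{CR^2}{|\log r^2|}.
\]
Let $r\to0$. By \eqref{eq:bounded} we may apply Fatou's lemma, and
Proposition \ref{prop:energy} yields
\[
 \vol(f_0)\leq\frac1{2\pi}\int_0^{2\pi}\vol\bigl(f_{Re^{\sqrt{-1}x}}\bigr)\,dx.
\]
By Proposition \ref{prop:ext}, the integrand is the common value of
$\vol(f_t)$ for small $t\neq0$.
\end{proof}

\begin{rem}
Without the constancy of $\mu$, critical points split off from the origin,
and the maps $\gamma_s$ leave $S$ at values of $t$ which tend to $0$ with
$s$. The Schwarz lemma then gives no uniform bound near $t=0$.
\end{rem}

\section{Invariance of plurigenera for $\mu$-constant families}

\begin{thm}\label{thm:main}
Let $F$ be a $\mu$-constant family. Then:
\begin{enumerate}
\item for every $m\geq1$ and $0<c<1$, the colength of $\mathcal I_m(f_t^c)$
is independent of $t$;
\item over a neighborhood of each point of $\Delta$, the log canonical models
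of the pairs $(\C^{n+1},V_t)$ are the fibers of a flat family, obtained by
blowing up an ideal on $\C^{n+1}\times\Delta$;
\item for every $m\geq1$, the plurigenus $\delta_m(V_t)$ is independent of
$t$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\Delta$ is connected, it is enough to argue near one point, which we
take to be $t=0$. We use the notation of Section \ref{sec:ext}, and we fix
$q$ such that \eqref{eq:q} holds for $f_0$.

\smallskip
\emph{Step 1. We have $\fA_m|_t=\fa_m(f_t)$ for all $m$ and $t$.} By
Proposition \ref{prop:ext}, only the inclusion $\fA_m|_0\subset\fa_m(f_0)$
needs a proof. Let $g\in\fA_m|_0$, and put $I=\fa_{mq}(f_0)+(g^q)$. Then
$I^k\subset\fA_{kmq}|_0$ for every $k$. The latter ideal has the same
colength as $\fa_{kmq}(f_t)$ for $t\neq0$. Letting $k\to\infty$ through
divisible values and using Theorem \ref{thm:vol}, we get
\[
 e(I)\geq(mq)^{n+1}\vol(f_t)\geq(mq)^{n+1}\vol(f_0)=e(\fa_{mq}(f_0)).
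\]
By Theorem \ref{thm:rees}, $g^q$ belongs to the integrally closed ideal
$\fa_{mq}(f_0)$. Hence $g\in\fa_m(f_0)$.

\smallskip
\emph{Step 2. Proof of (1).} Choose a rational number $c'\in(c,1)$ such that
$\mathcal I_m(f_t^c)=\fa_m(f_t;c',0)$ for all $t$. This is possible by
\eqref{eq:perturb}, since the resolutions for $t\neq0$ all have the same
numerical data. Choose $k$ such that $l=km(1-c')$ is an integer. If
$G\in\fA_m(c',0)$, then $G^kF^l\in\fA_{km}$. By Step 1, the restriction $G_0$
of $G$ to $t=0$ satisfies $G_0^kf_0^l\in\fa_{km}(f_0)$. This means that
$G_0\in\fa_m(f_0;c',0)$. Together with Proposition \ref{prop:ext}, this shows
that
\[
 \mathcal I_m(f_t^c)=\fA_m(c',0)|_t\quad\text{for all }t.
\]
These ideals have constant colength.

\smallskip
\emph{Step 3. Proof of (2).} Put $\fA=\fA_q$. We claim that, after shrinking
$\Delta$,
\begin{equation}\label{eq:powers}
 \fA^k=\fA_{qk}\quad\text{for all }k\geq1.
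\end{equation}
By Step 1 and \eqref{eq:q}, both sides have the same restriction to $t=0$. By
\eqref{eq:flat}, we get $\fA_{qk}=\fA^k+t\,\fA_{qk}$ at the origin. So
\eqref{eq:powers} holds near the origin by Nakayama's lemma, on a
neighborhood which may depend on $k$.

To remove this dependence, let $\mathcal R$ be the Noetherian ring of
functions holomorphic near a smaller closed disk. The sections of
$\bigoplus_k\fA^k/\fA^{k+1}$ over that disk form a finitely generated
$\mathcal R$-algebra. Its $\mathcal R$-torsion is a finitely generated ideal,
so it is killed by a single nonzero element of $\mathcal R$. After shrinking
$\Delta$, all the sheaves $\OO_{\mathcal U}/\fA^k$ are therefore torsion-free
over $\Delta\setminus\{0\}$. The subsheaf $\fA_{qk}/\fA^k$ vanishes near
$t=0$, so it is a torsion sheaf, and hence zero. This proves
\eqref{eq:powers}.

Let $\mathcal Y\to\mathcal U$ be the blow-up of $\fA$. It is flat over
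$\Delta$. By \eqref{eq:powers}, \eqref{eq:flat} and Step 1, its
scheme-theoretic fiber over $t_0$ is
\[
 \Proj\bigoplus_k\fA_{qk}/(t-t_0)\fA_{qk}=\Proj\bigoplus_k\fa_{qk}(f_{t_0}).
\]
This is the log canonical model $Y_{t_0}$ of $(\C^{n+1},V_{t_0})$. Moreover,
the Cartier divisor $\mathcal D$ defined by $\fA\OO_{\mathcal Y}$ restricts
on $Y_t$ to $qD_t$, where $D_t$ is the divisor $D$ attached to $f_t$ in
Section 2.2.

\smallskip
\emph{Step 4. Proof of (3).} Suppose first that $\fa_q(f_0)\neq\OO$. By
Corollary \ref{cor:delta} and (1), it suffices to show that $\fa_m^+(f_t)$
has constant colength. Choose $\tau>0$ such that
$\fa_m^+(f_t)=\fa_m(f_t;1,\tau)$ for all $t$. By Proposition \ref{prop:ext},
we have to prove that $G_0\in\fa_m^+(f_0)$ for every $G\in\fA_m(1,\tau)$.

By \eqref{eq:powers} we have $G^q\in\fA^m$, so $G^q$ defines a holomorphic
section $\sigma$ of $\OO_{\mathcal Y}(-m\mathcal D)$. For $t\neq0$, the
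restriction of $G$ belongs to $\fa_m^+(f_t)$. Hence $\sigma$ vanishes along
every component of $D_t$. Now $\Supp\mathcal D$ has pure dimension $n+1$,
while its fiber over $t=0$ has dimension $n$. So $\Supp\mathcal D$ is the
closure of its part over $\{t\neq0\}$, and $\sigma$ vanishes on $\Supp D_0$
as well. Since $\fa_q(f_0)$ is $\fm$-primary, $\Supp D_0$ is the whole fiber
of $Y_0$ over the origin. For every divisor $E$ over the origin we conclude,
using \eqref{eq:lc}, that
\[
 \ord_EG_0>m\ord_ED_0\geq m(N_E-A_E).
\]
Thus $G_0\in\fa_m^+(f_0)$.

Suppose finally that $\fa_q(f_0)=\OO$. By Step 1, $\fa_q(f_t)=\OO$ for all
$t$, so that $N_E\leq A_E$ for all $E$ over the origin of each fiber. Then
$\fa_m^+(f_t)$ equals $\OO$ if all these inequalities are strict, and equals
$\fm$ otherwise. In either case it does not depend on $m$. By Corollary
\ref{cor:delta}, $\delta_m(V_t)=\delta_1(V_t)$ is the geometric genus, which
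is constant by \cite{Sai83,Var82,Ste85}.
\end{proof}

\end{document}
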